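\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\Spec}{Spec}

\title{Base points on smooth limits of hypersurfaces of prime degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D06, 14J70, 14C20}
\keywords{hypersurface, specialization, limit linear system}

\begin{document}

\begin{abstract}
Mori asked whether a smooth limit of hypersurfaces of prime degree $d$ and dimension $n\ge 3$ is again a hypersurface. We give a partial answer, valid in every characteristic, including mixed characteristic. For all such $d$ and $n$, the answer is affirmative if the limit linear system is resolved by one exceptional divisor over a point, or if its base scheme is a finite local complete intersection. For $n\ge 2d-3$ it is affirmative with no condition on the base scheme.
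\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be a discrete valuation ring with uniformizer $t$, fraction field $K$ and algebraically closed residue field $k$.
Let $\cX\to\Spec A$ be a smooth proper morphism whose generic fiber is a hypersurface of degree $d\ge 2$ in $\PP^{n+1}_K$ and whose special fiber $X$ is projective.
We call $X$ a {\em smooth limit} of hypersurfaces of degree $d$.
The hyperplane bundle extends to a line bundle $\cL$ on $\cX$, and we put $L:=\cL|_X$.
The image $V$ of $H^0(\cX,\cL)$ in $H^0(X,L)$ has dimension $n+2$ and is called the {\em limit linear system}.
We write $B\subset X$ for its base scheme and
$$
\phi\colon X^{\circ}:=X\setminus B\longrightarrow \PP^{n+1}_k
$$
for the morphism it defines.
For $P\in B$, let $\Lambda_P\subset\PP^{n+1}_k$ be the fiber over $P$ of the closure of the graph of $\phi$, with its reduced structure.
If $P$ is an isolated point of $B$, then $\Lambda_P$ has pure dimension $n-1$.

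In \cite{Mor}, Mori showed that hypersurfaces of composite degree have smooth limits which are not hypersurfaces. He asked whether this can happen when $d$ is prime and $n\ge 3$ (\cite[p.~642]{Mor}; see \cite[Question~1]{OS} for the formulation in arbitrary characteristic).
For prime $d$ the only issue is whether $B$ is empty.
We prove the following.

\begin{thm}[Theorem~\ref{Primethm}]\label{primethm}
Let $X$ be a smooth limit of hypersurfaces of prime degree $d$ and dimension $n\ge 3$, in any characteristic.
Assume one of the following conditions:

\smallskip
\noindent
$(1)$ $B$ is finite, and the irreducible components of $\bigcup_{P\in B}\Lambda_P$ all have the same degree.

\smallskip
\noindent
$(2)$ $B$ is a finite local complete intersection.

\smallskip
\noindent
$(3)$ $\dim B<n/2-1-\log_2 d$.

\smallskip
\noindent
$(4)$ $n\ge 2d-3$.

\smallskip
\noindent
Then $B$ is empty and $\phi$ embeds $X$ as a hypersurface of degree $d$.
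\end{thm}

Condition $(1)$ holds, for example, when $\phi$ becomes a morphism after one ordinary or weighted blow-up of a point, whatever the multiplicity of that base point.
Theorem~\ref{primethm} does not settle Mori's question in full.
It leaves open, for $3\le n\le 2d-4$, the base loci of positive dimension and the finite base loci with components of unequal degrees in $(1)$, as far as $(2)$ and $(3)$ do not exclude them.

In characteristic zero, the cases $d=2,3$ follow from work of Brieskorn and Fujita (see \cite{Fuj}, \cite{OS}).
Ottem and Schreieder \cite{OS} gave an affirmative answer for $(n,d)=(3,5)$ and $(3,7)$ in any characteristic, and for $d=5$, $n\ge 4$ in characteristic zero.
In dimensions one and two the answer is negative, by the examples of Griffin \cite{Gri} and Horikawa \cite{Hor}. More examples for curves were found by DeVleming and Stapleton \cite{DS}.
Reid constructed a limit of quintic threefolds which has an isolated base point and is smooth except for two nodes (see \cite{OS}).
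Conditions $(1)$ and $(2)$ show that the single simple base point of the quintic examples cannot occur on a smooth limit of dimension at least three, in any prime degree.
When $\phi$ is a morphism, Catanese and Lee \cite{CL} described the structure of $X$ over $\mathbb{C}$.

The proofs in \cite{OS} classify polarized varieties with given numerical invariants.
We use the family itself.
The set $\Lambda_P$ is a limit of small pieces of the generic fiber which collapse to $P$.
If it met $\phi(X^{\circ})$ in the expected dimension, the intersection would persist over $K$, and two different points of the generic fiber would have the same image in $\PP^{n+1}_K$.
This gives the next theorem, in which $d$ need not be prime.

\begin{thm}[Theorem~\ref{Basethm}]\label{basethm}
Let $X$ be a smooth limit of hypersurfaces of degree $d$ and dimension $n\ge 3$. If $k$ has characteristic $p>0$, assume that $p^2\nmid d$.
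Let $P$ be a closed point of $B$.

\smallskip
\noindent
$(1)$ The Zariski tangent space $T_PB$ has dimension at least $n/2-1$.

\smallskip
\noindent
$(2)$ If $P$ is isolated in $B$, then every irreducible component of $\phi^{-1}(\Lambda_P)$ has dimension at least $n-1$.

\smallskip
\noindent
$(3)$ If $P$ is isolated in $B$, then $B$ is not a local complete intersection at $P$.
\end{thm}

Part $(2)$ produces a divisor on $X$ which $\phi$ maps into a subvariety of codimension two.
Primality forces this divisor to have large degree, while a cone over the subvariety forces it to have small degree.
This contradiction proves Theorem~\ref{primethm}~$(1)$.

The paper has three sections.
Numerical properties of the limit linear system are collected in \S1.
Theorem~\ref{basethm} is proved in \S2, and Theorem~\ref{primethm} is deduced from it in \S3.

\section{Intersection numbers of the limit linear system}

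Throughout the paper we assume that $n\ge 3$, and that $p^2\nmid d$ if $k$ has characteristic $p>0$.
The second condition always holds for prime $d$.

The bundle $\cL$ exists because $\cX$ is regular.
The $A$-module $H^0(\cX,\cL)$ is free of rank $n+2$, and its reduction modulo $t$ injects into $H^0(X,L)$.
A basis $x_0,\ldots,x_{n+1}$ defines a morphism
$$
\Phi\colon \cX^{\circ}:=\cX\setminus B\longrightarrow\PP^{n+1}_A,
$$
which is a closed immersion on the generic fiber and equals $\phi$ on the special fiber.
Let $Y$ be the closure of $\phi(X^{\circ})$. It lies in no hyperplane, so
\begin{equation}\label{mindeg}
\deg Y\ge n+2-\dim Y\ge 2.
\end{equation}
For a subspace $W\subset V$, let $Z(W)\subset X$ be its common zero locus.
For a closed point $P\in B$, let $V_P\subset V$ be the space of sections vanishing to order at least two at $P$.
The linear parts of the sections in $V$ cut out $T_PB$ in $T_PX$, so
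\begin{equation}\label{VP}
\dim V_P=\dim T_PB+2.
\end{equation}
Degrees of cycles on $X$ are taken with respect to $L$. By flatness, $L^n=d$.

\begin{lem}\label{numlem}
The line bundle $L$ is ample. Every subvariety $Z\subset X$ of codimension $j<n/2$ is numerically equivalent to $aL^j$ for a positive integer $a$.
\end{lem}

\begin{proof}
Let $\ell$ be a prime invertible in $k$.
By smooth proper base change and the weak Lefschetz theorem \cite[VI.4.2, VI.7.1]{Mil}, the group $H^{2j}(X,\ZZ_\ell(j))$ is freely generated by $c_1(L)^j$ for $j<n/2$.
Taking $j=1$, we see that $X$ has Picard number one.
Since $L$ is represented by a non-zero effective divisor, it is ample.

The class of $Z$ is $a\,c_1(L)^j$ with $a\in\ZZ_\ell$, and $a=\deg Z/d$ is a positive rational number independent of $\ell$.
Thus only the characteristic $p$ can divide its denominator.
It does not, because $a^2d=Z^2L^{n-2j}$ is an integer and $p^2\nmid d$.
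\end{proof}

\begin{lem}\label{reglem}
If $W\subset V$ has dimension $c\le (n+1)/2$, then $Z(W)$ has pure codimension $c$.
\end{lem}

\begin{proof}
We use induction on $c$, the case $c\le 1$ being clear.
Let $W'\subset W$ be any hyperplane.
Then $Z(W')$ supports an effective cycle of codimension $c-1<n/2$ and degree $d$.
By Lemma~\ref{numlem} each of its components has degree at least $d$, so $Z(W')$ is irreducible.
If $Z(W)$ had a component of codimension $c-1$, we would get $Z(W')=Z(W)$ for every $W'$.
But a point outside $Z(W)$ lies in $Z(W')$ for the hyperplane $W'$ of sections vanishing there.
\end{proof}

The following fact is due to Ottem and Schreieder \cite{OS}. We include a short proof.

\begin{lem}\label{freelem}
If $d$ is prime and $B$ is empty, then $\phi$ is an isomorphism onto a hypersurface of degree $d$.
\end{lem}

\begin{proof}
The morphism $\phi$ is finite and $d=\deg\phi\cdot\deg Y$.
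By \eqref{mindeg}, $Y$ is a hypersurface of degree $d$.
Hence $\OO_Y$ has the Hilbert polynomial of the generic fiber, and by flatness so does $\phi_*\OO_X$.
The inclusion $\OO_Y\subset\phi_*\OO_X$ is therefore an equality.
\end{proof}

Let $\sigma\colon\widetilde X\to X$ be the normalized blow-up of $B$, let $\widetilde\phi\colon\widetilde X\to Y$ be the induced morphism, and put $H:=\widetilde\phi^{*}\OO(1)$.
Then $\sigma^*L=H+F$, where $F$ is an effective Cartier divisor with support $\sigma^{-1}(B)$.
We consider the non-negative integers
$$
h_i:=(\sigma^*L)^{n-i}H^i\qquad (0\le i\le n).
$$
Let $s_1,\ldots,s_n\in V$ be general, with zero divisors $D_1,\ldots,D_n$.
The corresponding members of $|H|$ meet properly, and no component of an intersection of some of them lies in $\sigma^{-1}(B)$.
So $h_i$ is the degree of the closure $Z_i$ in $X$ of the cycle $D_1\cdots D_i$ on $X^{\circ}$, and
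\begin{equation}\label{cycle}
Z_{i-1}\cdot D_i=Z_i+(\text{an effective cycle supported on }B).
\end{equation}
It follows that $d=h_0\ge h_1\ge\cdots\ge h_n$, that $h_i=d$ for $i<n-\dim B$, and that $h_i>0$ exactly when $i\le\dim Y$.
Since $\sigma^*L$ and $H$ are nef, the Khovanskii--Teissier inequalities, which hold in any characteristic \cite[\S1.6]{Laz}, give
\begin{equation}\label{KT}
h_i^2\ge h_{i-1}h_{i+1}.
\end{equation}

\begin{lem}\label{droplem}
Let $B_1$ be an irreducible component of $B$ of dimension $\beta$. Put $r:=n-\beta$, and let $\tau$ be the dimension of $T_PB$ at a general point $P$ of $B_1$.
Then
$$
h_{r-1}-h_r\ge 2^{\tau-\beta}.
$$
\end{lem}

\begin{proof}
Near the generic point of $B_1$, the scheme $B$ has codimension $r$.
So $D_1\cap\cdots\cap D_{r-1}$ has no component inside $B$ there, and the coefficient of $B_1$ in \eqref{cycle} for $i=r$ is the length $\mu$ of $\OO_{X,B_1}/(s_1,\ldots,s_r)$.
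Thus $h_{r-1}-h_r\ge\mu$.

Near a general point $P\in B_1$, the set $D_1\cap\cdots\cap D_r$ is $B_1$, which is smooth with its reduced structure.
Choose $z_1,\ldots,z_\beta\in\fm_P$ restricting to coordinates on $B_1$.
Then $s_1,\ldots,s_r,z_1,\ldots,z_\beta$ is a system of parameters of $\OO_{X,P}$ of colength $\mu$.
Its linear parts span a space of dimension at most $(n-\tau)+\beta$.
After a linear change, at least $\tau-\beta$ of these $n$ functions lie in $\fm_P^2$.
The colength is at least the product of the multiplicities \cite[Corollary~12.4]{Ful}, so $\mu\ge 2^{\tau-\beta}$.
\end{proof}

The next lemma extends an argument used for quintics in \cite{OS}.

\begin{lem}\label{dimlem}
If $d$ is prime and $B$ is non-empty, then $\dim Y\ge n-\dim B$.
\end{lem}

\begin{proof}
Put $\beta:=\dim B$ and $r:=n-\beta$.
Since $h_{r-1}=d$, we have $\dim Y\ge r-1$. Suppose that equality holds.
Then $d=h_{r-1}$ is the product of $\deg Y$ and the degree of a general fiber.
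By \eqref{mindeg} and primality, the closure $\Gamma_y$ of $\phi^{-1}(y)$ is irreducible of dimension $\beta+1$ and degree one for general $y\in Y$.

The restriction of $V$ to $\Gamma_y$ is spanned by a single section $s_y$, which vanishes only on $B$.
Its divisor has degree one, so it is a $\beta$-dimensional component of $B$ with multiplicity one.
As $B$ has finitely many components, one of them, say $B_1$, occurs for a dense set of points $y$.
Among these, choose $y_0,\ldots,y_{n+1}$ spanning $\PP^{n+1}_k$.

Let $P\in B_1$ be general.
For each $i$, the Cartier divisor $\{s_{y_i}=0\}$ of $\Gamma_{y_i}$ is smooth at $P$, so $s_{y_i}$ does not lie in the square of the maximal ideal of $\OO_{\Gamma_{y_i},P}$.
Every section in $V_P$ therefore vanishes identically on $\Gamma_{y_i}$, which means that the corresponding linear form vanishes at $y_i$.
Hence $V_P=0$, contrary to \eqref{VP}.
\end{proof}

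\section{Excess intersections at a base point}

The aim of this section is the following restriction on base points.

\begin{thm}\label{Basethm}
Let $X$ be a smooth limit of hypersurfaces of degree $d$ and dimension $n\ge 3$. If $k$ has characteristic $p>0$, assume that $p^2\nmid d$.
Let $P$ be a closed point of $B$.

\smallskip
\noindent
$(1)$ The Zariski tangent space $T_PB$ has dimension at least $n/2-1$.

\smallskip
\noindent
$(2)$ If $P$ is isolated in $B$, then every irreducible component of $\phi^{-1}(\Lambda_P)$ has dimension at least $n-1$.

\smallskip
\noindent
$(3)$ If $P$ is isolated in $B$, then $B$ is not a local complete intersection at $P$.
\end{thm}

The injectivity of $\Phi$ on the generic fiber enters through the next lemma.
The expected dimension of the fiber product in it is $r-1$.

\begin{lem}\label{keylem}
Let $\cZ$ be an integral scheme, flat and of finite type over $A$, with generic fiber of dimension $r$ and special fiber $Z$.
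Let $\iota\colon\cZ\to\cX$ and $\psi\colon\cZ\to\PP^{n+1}_A$ be $A$-morphisms such that $\iota$ maps the points of $Z$ into $B$, and $\psi=\Phi\circ\iota$ on the generic fiber.
Then $X^{\circ}\times_{\PP^{n+1}_k}Z$ has dimension at least $r$ at each of its closed points.
\end{lem}

\begin{proof}
Put $\cF:=\cX^{\circ}\times_{\PP^{n+1}_A}\cZ$, and let $w=(q,z)$ be a closed point of its special fiber.
The local ring of $\cX^{\circ}\times_A\cZ$ at $w$ has dimension $n+r+1$.
Since $\cF$ is the inverse image of the diagonal of $\PP^{n+1}_A$, it is defined near $w$ by $n+1$ equations.
Hence $\dim\OO_{\cF,w}\ge r$.

Let $\Delta\subset\cX^{\circ}\times_A\cZ$ be the closed subscheme on which the first projection agrees with $\iota$ composed with the second projection.
It contains the generic fiber of $\cF$, because $\Phi$ is a closed immersion over $K$.
It does not contain $w$, because $\iota(z)\in B$ and $q\notin B$.
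Thus a neighborhood of $w$ in $\cF$ has empty generic fiber, and $t$ is nilpotent in $\OO_{\cF,w}$.
We conclude that $\dim\OO_{\cF,w}/(t)\ge r$.
\end{proof}

We apply Lemma~\ref{keylem} to two schemes $\cZ$.
The first records the linear terms of $V$ at a base point.

\begin{lem}\label{linlem}
Let $P\in B$ be a closed point and put $c:=\dim V_P$.
Then $Z(V_P)$ has dimension at least $n-c+1$ at each of its closed points outside $B$.
\end{lem}

\begin{proof}
Let $q\in Z(V_P)\setminus B$ and put $\rho:=n+2-c$.
Choose a basis $u_1,\ldots,u_\rho,y_1,\ldots,y_c$ of $H^0(\cX,\cL)$ such that the $y_j$ reduce to a basis of $V_P$ and $u_1(q)\neq 0$.
Trivializing $\cL$ near $P$, we regard these sections as functions.

The differentials of $u_1,\ldots,u_\rho$ on $X$ are independent at $P$.
We complete them to \'etale coordinates of $\cX$ over $A$ centered at $P$, and set the remaining $n-\rho$ coordinates equal to zero.
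This gives a locally closed subscheme $\mathcal{U}\subset\cX$ containing $P$ such that $u=(u_1,\ldots,u_\rho)\colon\mathcal{U}\to\Aff^{\rho}_A$ is \'etale.
After shrinking $\mathcal{U}$, the point $P$ is its only point over the origin of the special fiber, and
\begin{equation}\label{yj}
y_j\in(u_1,\ldots,u_\rho)^2+(t)\quad\text{on }\mathcal{U}.
\end{equation}

Let $A':=A[\varepsilon]/(\varepsilon^2-t)$, which is a discrete valuation ring.
Let $\cZ$ be the fiber product of $u$ with the morphism
$$
\Aff^{\rho-1}_{A'}\longrightarrow\Aff^{\rho}_A,\qquad (v_2,\ldots,v_\rho)\longmapsto(\varepsilon,\varepsilon v_2,\ldots,\varepsilon v_\rho),
$$
and let $\iota\colon\cZ\to\mathcal{U}\subset\cX$ be the projection.
Then $\cZ$ is smooth over $A'$ of relative dimension $\rho-1$, and its reduced special fiber is $\{P\}\times\Aff^{\rho-1}_k$.
We keep only the connected component containing this fiber.
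By \eqref{yj}, each $y_j$ is divisible by $\varepsilon^2$ on $\cZ$.
So
$$
\psi:=(1:v_2:\cdots:v_\rho:y_1/\varepsilon:\cdots:y_c/\varepsilon)
$$
is a morphism which equals $\Phi\circ\iota$ on the generic fiber.
It identifies the reduced special fiber with the locus $\{u_1\neq 0,\ y_1=\cdots=y_c=0\}$ of $\PP^{n+1}_k$.
The inverse image of this locus under $\phi$ is a neighborhood of $q$ in $Z(V_P)$.
By Lemma~\ref{keylem}, it has dimension at least $\rho-1=n-c+1$ at $q$.
\end{proof}

The second scheme records the whole exceptional locus over an isolated base point.

\begin{lem}\label{liftlem}
Let $P$ be an isolated point of $B$ and let $y\in\Lambda_P$ be a closed point.
Then there are $\cZ$, $\iota$, $\psi$ as in Lemma~\ref{keylem}, with $r=n-1$, such that $\psi$ identifies $Z_{\mathrm{red}}$ with a locally closed subset of $\Lambda_P$ containing $y$.
\end{lem}

\begin{proof}
Let $\Spec R\subset\cX$ be an affine neighborhood of $P$ which contains no other base point and on which $\cL$ is trivial.
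We regard the $x_i$ as elements of $R$.
The radical of $(x_0,\ldots,x_{n+1})$ is the maximal ideal $\fm$ of $P$.
Put $\overline R:=R/tR$, and let $\fb\subset\overline R$ be the ideal of $B$.
The closure of the graph of $\phi$ is the blow-up of $B$, so $\Lambda_P$ is the support of
$$
\mathrm{Proj}\bigoplus_{j\ge0}\fb^j/\fm\fb^j\subset\PP^{n+1}_k.
$$
Hence $\Lambda_P$ is cut out by the reductions of finitely many forms $G$ over $A$ satisfying
\begin{equation}\label{forms}
G(x_0,\ldots,x_{n+1})\in\fm\,(x_0,\ldots,x_{n+1})^{\deg G}+tR.
\end{equation}
Fix an integer $N$ greater than their degrees.

We may assume that the zeroth coordinate of $y$ is non-zero. Let $\Lambda'\subset\Aff^{n+1}_k$ be the corresponding affine part of $\Lambda_P$.
Put $\theta:=t/x_0^N$ and
$$
S:=R\left[\frac{x_1}{x_0},\ldots,\frac{x_{n+1}}{x_0},\theta\right]\subset R\left[\frac1{x_0}\right].
$$
This is a domain of finite type over $A$, and its local rings at closed points of the special fiber have dimension $n+1$.
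Let $E\subset\Spec S$ be the reduced zero locus of $x_0$.
All the $x_i$ vanish on $E$, so $E$ lies over $P$.
Thus $(x_1/x_0,\ldots,x_{n+1}/x_0,\theta)$ embeds $E$ as a closed subset of $\Aff^{n+1}_k\times\Aff^1_k$, of pure dimension $n$.
We claim that
\begin{equation}\label{sandwich}
\Lambda'\times\{0\}\subset E\subset\Lambda'\times\Aff^1_k.
\end{equation}
Dividing \eqref{forms} by $x_0^{\deg G}$ and using $t=\theta x_0^N$, we get
$$
G(1,x_1/x_0,\ldots,x_{n+1}/x_0)\in\fm S+x_0S,
$$
which gives the second inclusion.
The reduction $R[1/x_0]\to\overline R[1/x_0]$ sends $\theta$ to zero and maps $S$ onto $\overline R[x_1/x_0,\ldots,x_{n+1}/x_0]$.
This is the coordinate ring of a chart of the blow-up of $B$, in which the zero locus of $x_0$ is $\Lambda'$. The first inclusion follows.

Since $\dim\Lambda'=n-1$ and $E$ has pure dimension $n$, \eqref{sandwich} shows that a component of $E$ through $(y,0)$ is the product of a component of $\Lambda'$ with $\Aff^1_k$.
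In particular $z:=(y,1)$ belongs to $E$.
Let $\cZ$ be an irreducible component of $\{\theta=1\}\subset\Spec S$ through $z$, with its reduced structure.
Then $\dim\OO_{\cZ,z}=n$.
On $\cZ$ we have $t=x_0^N$, so its special fiber is supported in $\Lambda'\times\{1\}$, which has dimension $n-1$.
Therefore $\cZ$ dominates $\Spec A$, and it is flat of relative dimension $n-1$.
We take for $\iota$ the natural map to $\Spec R$, and $\psi:=(1:x_1/x_0:\cdots:x_{n+1}/x_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Basethm}]
(1) Put $c:=\dim V_P$ and suppose that the assertion fails.
By \eqref{VP} we have $2c<n+2$, that is, $c\le(n+1)/2$.
By Lemma~\ref{reglem}, $Z(V_P)$ has pure dimension $n-c$.
It passes through $P$, and
$$
\dim_PB\le\dim T_PB=c-2<n-c.
$$
So $Z(V_P)$ has a closed point outside $B$. This contradicts Lemma~\ref{linlem}.

(2) Let $q\in\phi^{-1}(\Lambda_P)$ be a closed point, and take $\cZ$ as in Lemma~\ref{liftlem} for $y=\phi(q)$.
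Then $X^{\circ}\times_{\PP^{n+1}_k}Z_{\mathrm{red}}$ is supported on a locally closed subset of $\phi^{-1}(\Lambda_P)$ containing $q$.
By Lemma~\ref{keylem}, it has dimension at least $n-1$ at $q$.

(3) Suppose that the ideal $\fb_P$ of $B$ in $\OO_{X,P}$ is generated by $n$ elements.
Then the kernel $W$ of the surjection $V\to\fb_P/\fm_P\fb_P$ has dimension two.
The linear forms in $W$ vanish on $\Lambda_P$, and they cut it out because $\dim\Lambda_P=n-1$.
Hence $\phi^{-1}(\Lambda_P)=Z(W)\setminus B$.
By Lemma~\ref{reglem}, $Z(W)$ has pure dimension $n-2\ge 1$.
It passes through the isolated point $P$ of $B$, so it is not contained in $B$.
This contradicts (2).
\end{proof}

\begin{rem}
Lemmas~\ref{keylem}--\ref{liftlem} do not use Lemma~\ref{numlem}, and they also hold for $n=2$.
For a limit of surfaces with a simple base point, as in \cite{Hor}, they say that the pencil of sections singular at that point has a fixed curve.
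This is possible there because $L$ need not generate the Picard group.
\end{rem}

\section{Limits of hypersurfaces of prime degree}

We now combine Theorem~\ref{Basethm} with the results of \S1.

\begin{thm}\label{Primethm}
Let $X$ be a smooth limit of hypersurfaces of prime degree $d$ and dimension $n\ge 3$, in any characteristic.
Assume one of the following conditions:

\smallskip
\noindent
$(1)$ $B$ is finite, and the irreducible components of $\bigcup_{P\in B}\Lambda_P$ all have the same degree.

\smallskip
\noindent
$(2)$ $B$ is a finite local complete intersection.

\smallskip
\noindent
$(3)$ $\dim B<n/2-1-\log_2 d$.

\smallskip
\noindent
$(4)$ $n\ge 2d-3$.

\smallskip
\noindent
Then $B$ is empty and $\phi$ embeds $X$ as a hypersurface of degree $d$.
\end{thm}

\begin{proof}
By Lemma~\ref{freelem}, it is enough to show that $B$ is empty.
We suppose that it is not, and derive a contradiction in each case.

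\smallskip

(1) Put $\Lambda:=\bigcup_{P\in B}\Lambda_P=\widetilde\phi(\mathrm{Supp}\,F)$, and let $\delta$ be the common degree of its components.
By Lemma~\ref{dimlem}, $Y$ is a hypersurface, so $h_n>0$.
Since $B$ is finite, $h_{n-1}=d$. Therefore
\begin{equation}\label{deltad}
\delta\le F\cdot H^{n-1}=h_{n-1}-h_n<d.
\end{equation}

Fix $P\in B$, and choose a prime divisor $X'\subset X$ disjoint from $B$.
As $L$ is ample, $\phi$ is finite on $X'$.
Both $\phi(X')$ and $\Lambda_P$ are closed of dimension $n-1$, and $2(n-1)\ge n+1$, so they meet.
Thus $\phi^{-1}(\Lambda_P)$ is non-empty.
It is not all of $X^{\circ}$, because $\dim Y=n$.
By Theorem~\ref{Basethm}~(2), there are a prime divisor $G\subset X$ and a component $\Lambda_1$ of $\Lambda_P$ such that
$$
\phi(G\cap X^{\circ})\subset\Lambda_1.
$$
By Lemma~\ref{numlem}, $G$ is numerically equivalent to $\gamma L$ for a positive integer $\gamma$.

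We first bound $\gamma$ from below.
A component of $\sigma^*G$ is either the strict transform of $G$ or a component of $F$, so $\widetilde\phi$ maps it into $\Lambda$.
Hence $\widetilde\phi_*\sigma^*G$ is an integral combination of the components of $\Lambda$.
Its degree is
$$
\sigma^*G\cdot H^{n-1}=\gamma h_{n-1}=\gamma d,
$$
so $\delta$ divides $\gamma d$.
Since $d$ is prime, \eqref{deltad} gives
\begin{equation}\label{lower}
\gamma\ge\delta.
\end{equation}

Next we bound $\gamma$ from above.
Let $q\in X^{\circ}$ be general and put $y:=\phi(q)$, so that $q\notin G$ and $y\notin\Lambda$.
The cone $C_y$ over $\Lambda_1$ with vertex $y$ is an irreducible hypersurface of some degree $m\le\delta$.
It differs from $Y$: otherwise $Y$ would contain the line joining two of its general points and would be a hyperplane.
The equation of $C_y$ therefore gives a non-zero section of $L^{\otimes m}$, which vanishes on $G$ and at $q$.
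Its divisor is $G+G'$ with $G'$ effective and non-zero.
Thus $\gamma<m\le\delta$, contrary to \eqref{lower}.

\smallskip

(2) This contradicts Theorem~\ref{Basethm}~(3).

\smallskip

(3) Let $B_1$ be a component of $B$ of maximal dimension $\beta$, and let $r$ and $\tau$ be as in Lemma~\ref{droplem}.
That lemma gives $2^{\tau-\beta}\le d$, and Theorem~\ref{Basethm}~(1) gives $\tau\ge n/2-1$.
Hence $\beta\ge n/2-1-\log_2d$, contrary to the assumption.

\smallskip

(4) We keep the notation of (3) and put $e:=\dim Y$.
By Lemma~\ref{dimlem}, $e\ge r$.
By Lemma~\ref{droplem},
$$
h_r\le h_{r-1}-2^{\tau-\beta}=d-2^{\tau-\beta}.
$$
We bound $h_r$ from below by the counting behind Fujita's estimate of base loci by the $\Delta$-genus \cite{Fuj}.
By \eqref{KT}, the ratios $h_i/h_{i-1}$ are non-increasing for $1\le i\le e$.
Since $h_r<h_{r-1}$, we obtain
$$
h_r>h_{r+1}>\cdots>h_e\ge\deg Y.
$$
Together with \eqref{mindeg}, this gives $h_r\ge(e-r)+(n+2-e)=\beta+2$.
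Using $2^{j}\ge j+1$ for integers $j\ge 0$ and Theorem~\ref{Basethm}~(1), we find
$$
d\ge\beta+2+2^{\tau-\beta}\ge\tau+3\ge\frac n2+2.
$$
Thus $n\le 2d-4$, contrary to the assumption.
\end{proof}

\begin{rem}
The proof of $(1)$ uses less than is assumed.
It suffices that $B$ is finite and that, for one point $P\in B$, the degree of each component of $\Lambda_P$ divides the degree of every component of $\Lambda$.
\end{rem}

\end{document}
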